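# Localization and intersection theory for higher Chow groups with modulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a localization theorem for the cycle complexes with modulus of F. Binda and S. Saito. It holds over any field, with integral coefficients and for a fixed modulus. Combining it with deformation to the normal cone, we show that higher Chow groups with modulus have pullbacks and intersection products for all pairs with smooth interior. No sheafification and no projectivity or affineness hypothesis is needed. We also deduce the moving lemma with modulus for all affine pairs with smooth interior.

## Introduction

Let $X$ be a scheme of finite type over a field $k$ and $D$ an effective Cartier divisor on $X$. We call $(X,D)$ a *pair* and $U=X\setminus D$ its *interior*. F. Binda and S. Saito [BS] attach to a pair a subcomplex $z^q(X|D,\bullet)$ of Bloch's cycle complex, whose homology groups $\mathrm{CH}^q(X|D,n)$ are the *higher Chow groups with modulus*. They include the additive higher Chow groups of [BE, KL],
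$$\mathrm{TCH}^q(S,n+1;m)=\mathrm{CH}^q\big(S\times\mathbb A^1\,|\,(m+1)(S\times 0),\,n\big).$$
These groups are meant to be a relative motivic cohomology. A basic problem is therefore to construct pullbacks along arbitrary morphisms, and intersection products, when the interiors are smooth.

So far this problem has been approached through moving lemmas. For additive groups, A. Krishna and J. Park solved it for smooth projective $S$ [KP1, KP2], and W. Kai for smooth affine $S$ [Ka]. Beyond the additive case, the moving lemma is known for divisors on affine space [Ka] and for very ample divisors on projective schemes [KP4]. For general pairs, Kai proved it locally for the Nisnevich topology. This gives pullbacks and products on Nisnevich hypercohomology, which differs in general from $\mathrm{CH}^q(X|D,n)$. Krishna and Park show in [KP4] that linear projections do not suffice for general affine or projective pairs, and they leave these cases open.

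Our starting point is a localization theorem. For a scheme $T$ over $U$ we define a complex $z_r(T/X,\bullet)$ by imposing the modulus condition at all valuations centred on $X$. For $T=U$ this is the complex of Binda and Saito, indexed by dimension.

**Theorem A.** *For every pair $(X,D)$, every $U$-scheme $T$ and every closed subscheme $Z\subset T$, restriction is a quasi-isomorphism*
$$z_r(T/X,\bullet)\big/z_r(Z/X,\bullet)\longrightarrow z_r((T\setminus Z)/X,\bullet).$$

As in [Ka], a *morphism of pairs* $f:(Y,E)\to(X,D)$ is a morphism $Y\to X$ such that $E\subset f^{-1}(D)$ as subschemes.

**Theorem B.** *The groups $\mathrm{CH}^q(X|D,n)$ form a contravariant functor on the category of all pairs with smooth interior. The pullback is the usual one on cycles in good position. If $X\setminus D$ and $X\setminus D'$ are smooth, there are products*
$$\mathrm{CH}^q(X|D,n)\otimes \mathrm{CH}^{q'}(X|D',n')\longrightarrow \mathrm{CH}^{q+q'}(X|D+D',n+n').$$
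*They are associative, commutative up to the sign $(-1)^{nn'}$, compatible with pullbacks, and satisfy the projection formula.*

In particular, additive higher Chow groups are contravariant on all smooth schemes.

Let $\mathcal W$ be a finite set of equidimensional locally closed subsets of $U$. Denote by $z^q_{\mathcal W}(X|D,\bullet)$ the subcomplex of cycles that meet $A\times F$ properly for every $A\in\mathcal W$ and every face $F$ of the cube.

**Theorem C.** *If $X$ is affine and $U$ is smooth, the inclusion $z^q_{\mathcal W}(X|D,\bullet)\subset z^q(X|D,\bullet)$ is a quasi-isomorphism.*

The corresponding statement for projective $X$ is false (§4.3). Thus this moving lemma could not give Theorem B in general.

For $D=\emptyset$, Theorem A is the localization theorem of S. Bloch and M. Levine [Bl, Le2]. As in their work, we subdivide cubes by monomial maps. Such maps have large degree, and so they destroy the modulus condition. The main new step is to replace each coordinate of the cube by a root of a polynomial of large degree. The monomials enter only through the two lowest coefficients of this polynomial. These coefficients control how the roots approach the faces, but have little effect on their poles. This is carried out in the second section.

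Localization supplies the boundary maps needed for the construction of pullbacks by M. Rost [Ro], which we adapt in the third section. In the fourth we use it to extend cycles to a partial compactification, where they can be moved along curves.

### Conventions

Schemes are separated and of finite type over $k$. Smooth schemes are equidimensional, and flat morphisms have constant relative dimension. Valuations are trivial on $k$ and may have any rank. We put $[y]_v=\max(0,-v(y))$.

We write $\square=\mathbb A^1$. The faces of $\square^n$, including $\square^n$ itself, are defined by equations $y_i=0$ or $y_i=1$. For a face $F$, we let $F^\circ$ be the complement of its proper faces, and we call an index $i$ *free* if $y_i$ is not constant on $F$. The complex of a cubical abelian group is its quotient by the degenerate elements, with differential $d=\sum_i(-1)^{i-1}(\partial_i^0-\partial_i^1)$.

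## 1. Cycle complexes with modulus

In this section we define the complexes $z_r(T/X,\bullet)$ and the operations that exist on them at the level of cycles.

### 1.1. The modulus condition

Let $(X,D)$ be a pair and $T$ a $U$-scheme. A point $w\in T\times\square^n$ *has modulus* if
$$v(D)\leqslant [y_1]_v+\dots+[y_n]_v \tag{1}$$
for every valuation $v$ of $\kappa(w)$ that has a centre on $X$. Here $v(D)$ is the value of an equation of $D$ at the centre. Since valuations extend to field extensions, the condition depends only on the image of $w$ in $U\times\square^n$.

**Lemma 1.1.** *If $w$ has modulus, so does every specialization $w'$ of $w$.*

*Proof.* Let $v'$ be a valuation of $\kappa(w')$ centred on $X$. Choose a valuation $v_1$ of $\kappa(w)$ centred at $w'$, extend $v'$ to its residue field, and let $v$ be the composite valuation. Then $v$ and $v'$ have the same centre on $X$. An equation of $D$ at this centre is a unit for $v_1$, and the $y_i$ are integral for $v_1$. Hence (1) for $v$ is the same inequality as (1) for $v'$. ∎

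An integral closed subscheme $W\subset T\times\square^n$ of dimension $r+n$ is *admissible* if its generic point has modulus and
$$\dim W\cap(T\times F)\leqslant r+\dim F\quad\text{for every face }F. \tag{2}$$
The admissible cycles form a cubical abelian group $\underline z_r(T/X,\bullet)$. We denote its complex by $z_r(T/X,\bullet)$ and its homology by $\mathrm{CH}_r(T/X,n)$.

An inequality between Cartier divisors on a normal scheme can be tested on valuations. Applying this to the normalized closure of $W$ in $X\times(\mathbb P^1)^n$ gives $z_r(U/X,\bullet)=z_r(X|D,\bullet)$. As usual $z^q=z_{\dim U-q}$ when $U$ is equidimensional. If $f:Y\to X$ is proper and $f^*D$ is defined, the valuative criterion gives
$$z_r(f^{-1}(U)/X,\bullet)=z_r(Y|f^*D,\bullet). \tag{3}$$

### 1.2. Normalized representatives

The *connections* $\square^{n+1}\to\square^n$ multiply two adjacent coordinates. They map each face flatly onto a face, and $[yy']_v\leqslant[y]_v+[y']_v$. Pullback along them therefore preserves admissible cycles. The following lemma is standard; compare [KP3, §3].

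**Lemma 1.2.** *In a cubical abelian group with connections, every homology class has a representative all of whose faces vanish. Permutations of the coordinates act on $\mathrm{CH}_r(T/X,n)$ by their sign.*

*Proof.* The complex is isomorphic to its subcomplex $\bigcap_i\ker\partial_i^0$. The maps $\partial_i^1$ and the connections make this an augmented simplicial abelian group. The first assertion is then the simplicial normalization theorem.

Let $W$ have vanishing faces. Pull it back along $(z_1,z_2,z_3)\mapsto(z_1z_3,z_2)$, applied at two adjacent coordinates. The boundary of the result is $\pm(W+\tau W)$, where $\tau$ transposes these coordinates. ∎

### 1.3. Operations on cycle complexes

**1.3.1.** Proper pushforward and flat pullback along $U$-morphisms preserve admissible cycles. They commute with each other in cartesian squares.

**1.3.2.** Let $u$ be a unit on $T$. Add a first coordinate $y_0$ and impose the equation $(u-1)y_0=u$. The resulting cycle misses the faces $y_0=0,1$. We obtain a map
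$$\{u\}:z_r(T/X,n)\to z_{r-1}(T/X,n+1),\qquad d\{u\}=-\{u\}d.$$
By Lemma 1.2 we have $\{u\}\{u'\}=-\{u'\}\{u\}$ on homology.

**1.3.3.** Give $X\times X'$ the divisor $D\times X'+X\times D'$. Adding the inequalities (1) shows that the product of cycles defines a chain map
$$z_r(T/X,\bullet)\otimes z_{r'}(T'/X',\bullet)\to z_{r+r'}(T\times T'/X\times X',\bullet).$$

**1.3.4.** Let $f:(Y,E)\to(X,D)$ be a morphism of pairs, $T$ a scheme over $Y\setminus E$, and $T_U\subset T$ the inverse image of $U$. A subscheme of $T_U\times\square^n$ that is admissible for $(X,D)$ is closed in $T\times\square^n$. Indeed, a valuation centred at a boundary point would violate (1). Moreover $v(E)\leqslant v(D)$ for valuations centred on $Y$. We get a chain map
$$c_f:z_r(T_U/X,\bullet)\to z_r(T/Y,\bullet),$$
which commutes with the preceding operations.

**Remark 1.3.** To prove that one of the maps considered below is a quasi-isomorphism, we may assume that $k$ is infinite. Indeed, our complexes commute with increasing unions of finite extensions of $k$, and pullback followed by pushforward is multiplication by the degree. If $k$ is finite, it suffices to use its $\mathbb Z_2$-extension and its $\mathbb Z_3$-extension.

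## 2. Toric subdivisions and localization

In this section we prove Theorem A. We assume that $k$ is infinite and put $T^\circ=T\setminus Z$. The closure in $T\times\square^n$ of an admissible cycle on $T^\circ$ still has modulus, but it may violate (2). If the closure is admissible, we say that the cycle *extends*.

### 2.1. A dimension estimate

Let $V$ be an integral scheme and $(x_\alpha)_{\alpha\in S}$ a finite family of nonzero regular functions on $V$. For $M\geqslant1$, let $V_{S,M}$ be the closure of the graph of the rational maps
$$x^\ell=\prod_\alpha x_\alpha^{\ell_\alpha}:V\dashrightarrow\mathbb P^1,\qquad \ell\in\mathbb Z^S\cap[-M,M]^S.$$
For $\xi\in V_{S,M}$, let $\Lambda(\xi)$ be the set of these $\ell$ for which $x^\ell$ is a unit at $\xi$. Let $\rho(\xi)$ be the rank of the lattice it spans.

The next lemma is a form of the dimension property of tropical compactifications [Te].

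**Lemma 2.1.** *For all large $M$, every point $\xi\in V_{S,M}$ satisfies*
$$\operatorname{tr.deg}_k\kappa(\xi)+|S|-\rho(\xi)\leqslant\dim V .$$

*Proof.* Let $M'\geqslant M$ and let $\xi'\in V_{S,M'}$ lie over $\xi$. The field $\kappa(\xi')$ is generated over $\kappa(\xi)$ by the values of the $x^\ell$ with $\ell\in\Lambda(\xi')$. On a sublattice of rank $\rho(\xi)$ these values lie in $\kappa(\xi)$. The extension therefore has transcendence degree at most $\rho(\xi')-\rho(\xi)$. So the inequality at $\xi$ implies the inequality at $\xi'$.

The valuations of $k(V)$ centred on $V$ form a compact space for the constructible topology. Let $\Omega_M$ be the set of those whose centre on $V_{S,M}$ satisfies the inequality. These sets increase with $M$. They are open, since the inequality at $\xi$ implies it on the locally closed set of specializations of $\xi$ with the same $\Lambda$.

They also cover the space. Given $v$, take $M$ so large that $[-M,M]^S$ contains generators of $\{\ell:v(x^\ell)=0\}$. Then $|S|-\rho$ is at most the rational rank of $v$, and Abhyankar's inequality gives $v\in\Omega_M$.

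Hence $\Omega_M$ is the whole space for large $M$. Every point of $V_{S,M}$ is the centre of a valuation, so the lemma follows. ∎

### 2.2. Two complexes of cubes

**2.2.1.** Fix $n\geqslant1$ and $M\geqslant1$, and let $J\subset\{1,\dots,n\}$. A *$J$-cube* of dimension $m$ is a family $\gamma=(a_i,b_i,s_i,t_i)_{i\in J}$ of polynomials in $z_1,\dots,z_m$ with the following property. The variables can be partitioned into sets $\Pi_0$ and $\Pi_i$ ($i\in J$), possibly empty, so that:

* $a_i,b_i,s_i$ involve only variables of $\Pi_0\cup\Pi_i$;
* $t_i$ is $0$ or a product of distinct variables of $\Pi_i$, the empty product being $1$.

Faces are obtained by setting a variable equal to $0$ or $1$. A cube is degenerate if some variable does not occur in it. Let $G(J)$ be the complex of $J$-cubes modulo degenerate ones.

Write $\mu_{i,0}=a_i$ and $\mu_{i,1}=b_i$, and let $S(\gamma)\subset J\times\{0,1\}$ be the set of $\alpha$ with $\mu_\alpha\neq0$. We call $\gamma$ *toric* if:

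* $s_i=1$ for all $i$;
* each nonzero $\mu_\alpha$ is a monic monomial in the variables of $\Pi_0$;
* for every integer vector $\ell\in[-M,M]^{S(\gamma)}$, either $\mu^\ell$ or $\mu^{-\ell}$ is a polynomial.

Toric cubes span a subcomplex $G^{\rm tor}(J)$.

**Lemma 2.2.** *The augmentations $G(J)\to\mathbb Z$ and $G^{\rm tor}(J)\to\mathbb Z$ are quasi-isomorphisms.*

*Proof.* Add a new first variable to $\Pi_i$ and multiply the four components of index $i$ by it. This is a homotopy between the identity of $G(J)$ and the map that replaces these components by zero. Doing so for each $i$ proves the first assertion.

The same construction applied to $t_i$ alone preserves toric cubes. So it remains to treat the complex of toric cubes with all $t_i=0$. Filter it by $|S(\gamma)|$.

A nondegenerate cube with $S(\gamma)=S$ is given by the exponent vectors $\lambda_1,\dots,\lambda_m\in\mathbb N^S\setminus0$ of its variables. The hyperplanes $\ell^\perp$, for nonzero integer vectors $\ell\in[-M,M]^S$, divide $\mathbb R_{\geqslant0}^S$ into rational cones. The toric condition says that the $\lambda_j$ lie in a common closed cone. Setting $z_j=0$ makes $S$ smaller, and setting $z_j=1$ omits $\lambda_j$.

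The graded piece belonging to $S$ is thus, up to shift, the augmented ordered chain complex of a simplicial complex. Its simplices are the finite sets of nonzero lattice points lying in a common cone. It is covered by one full simplex for each cone. This cover has the same nerve as the cover of the standard simplex of $\mathbb R^S$ by the convex polytopes cut out by the cones. So the graded piece is acyclic if $S\neq\emptyset$. For $S=\emptyset$ it is $\mathbb Z$ in degree zero. ∎

**2.2.2.** Let $J=\{1,\dots,n\}$, and let $\delta^0$ be the $n$-dimensional cube with components $(z_i,1-z_i,0,z_i)$. A *face difference* is a chain $\gamma^0-\gamma^1$ in which the two cubes agree except at one index, where their components have the form $(0,1,s,0)$ and $(1,0,s,1)$.

**Lemma 2.3.** *In $G(\{1,\dots,n\})$ we have $\delta^0=\sigma+dh+\nu$, where $\sigma$ is a toric chain and $\nu$ is a linear combination of face differences.*

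*Proof.* For $i\in J$, let $\iota_i^0,\iota_i^1:G(J\setminus i)\to G(J)$ insert the components $(0,1,1,0)$ and $(1,0,1,1)$. These maps preserve toric cubes. For a family $c=(c_J)$ of chains and $J=\{i_1<\dots<i_l\}$, put
$$(\Delta c)_J=\sum_j(-1)^{j-1}(\iota^0_{i_j}-\iota^1_{i_j})\,c_{J\setminus i_j}.$$
Then $\Delta^2=0$ and $d\Delta=\Delta d$. The cubes $\delta_J=(z_i,1-z_i,1,z_i)_{i\in J}$ satisfy $d\delta=\Delta\delta$.

Start with $\sigma_\emptyset=\delta_\emptyset$ and $h_\emptyset=0$. By induction on $|J|$, choose $\sigma_J\in G^{\rm tor}(J)$ of degree $|J|$ and $h_J\in G(J)$ of degree $|J|+1$ such that
$$d\sigma=\Delta\sigma,\qquad dh=\delta-\sigma-\Delta h .$$
Lemma 2.2 allows this, because each right-hand side is a cycle of augmentation zero. This gives the required formula with $\delta_{\{1,\dots,n\}}$ in place of $\delta^0$.

Finally, the boundary of the cube $(z_i,1-z_i,z_0,z_i)_i$ is $\delta^0-\delta_{\{1,\dots,n\}}$ plus a combination of face differences. ∎

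### 2.3. The action of cubes on cycles

**2.3.1.** Fix $N\geqslant4$. Let $\Theta_1$ be the variety of triples $(R,c,c')$, where $c,c'$ are scalars and $R$ is a monic polynomial of degree $N$ with $R(0)R(1)\neq0$. Put $g_0=1+cs(1-t)$ and $g_1=1+c'st$, and consider the monic polynomial
$$P(y)=(y-t)R(y)+(t-g_0a)R(0)(1-y)+(g_1b-1+t)R(1)\,y .$$
It satisfies
$$P(0)=-g_0aR(0),\qquad P(1)=g_1bR(1), \tag{4}$$
and
$$P=\begin{cases}(y-z)R&\text{if }(a,b,s,t)=(z,1-z,0,z),\\ yR&\text{if }(a,b,s,t)=(0,1,s,0),\\ (y-1)R&\text{if }(a,b,s,t)=(1,0,s,1).\end{cases} \tag{5}$$

Let $\Theta=\Theta_1^n$ and $\theta=(\theta_i)\in\Theta(k)$. A $J$-cube $\gamma$ of dimension $m$ gives polynomials $P_i(y_i)\in k[z][y_i]$, formed from $\theta_i$ and $(a_i,b_i,s_i,t_i)$. For a locally closed subset $W\subset T\times\square^J$, put
$$W_\gamma=\{P_i(y_i)=0\text{ for all }i\in J\}\subset W\times\square^m .$$
If $W$ is closed, $W_\gamma$ is finite over $T\times\square^m$. The word *general* refers to a dense open subset of $\Theta$, which has rational points because $k$ is infinite.

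**Lemma 2.4.** *Let $\gamma$ be a $J$-cube.*

1. *If $N$ is large in terms of $\gamma$, then for every $\theta$ and every valuation $v$ of a residue field of $W_\gamma$ we have $\sum_i[y_i]_v\leqslant\sum_j[z_j]_v$.*
2. *Suppose $W$ satisfies (2). For general $\theta$ and every face $F'$ of $\square^m$, the part of $W_\gamma$ over $F'$ has dimension at most $r+\dim F'$.*

*Proof.* (1) The coefficients of $P_i$ in degrees $2,\dots,N$ are affine functions of $t_i$. The two remaining coefficients are polynomials in the variables of $\Pi_0\cup\Pi_i$, of degree at most some $L$ independent of $N$.

A root $y$ of a monic polynomial $y^{N+1}+\sum e_jy^j$ satisfies $[y]_v\leqslant\max_j[e_j]_v/(N+1-j)$. For $N\geqslant nL$ we therefore have
$$[y_i]_v\leqslant\sum_{z_j\in\Pi_i}[z_j]_v+\frac1n\sum_{z_j\in\Pi_0}[z_j]_v .$$
Sum over $i$.

(2) Fix a face $F$ of $\square^J$. We count the solutions $(w,z,\theta)$ with $w\in W\cap(T\times F^\circ)$ and $z\in F'^\circ$. Fix $w$, and fix the set of free indices at which $y_i=t_i$.

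If $y_i=t_i$, then $t_i\neq0,1$, so $t_i$ is a nonconstant monomial on $F'^\circ$. The equation $t_i=y_i$ imposes one condition on $z$. Distinct indices involve disjoint sets of variables.

If $y_i\neq t_i$, then $P_i(y_i)=0$ imposes one condition on $\theta_i$. Indeed $R(y_i)$, $R(0)$ and $R(1)$ are independent affine functions of $R$, and the coefficient $y_i-t_i$ of the first is nonzero.

There are $\dim F$ free indices. So the solutions form a set of dimension at most $r+\dim F'+\dim\Theta$. Take a general fibre over $\Theta$. ∎

**2.3.2.** Let $W$ be an admissible cycle on $T\times\square^J$. For $N$ large and $\theta$ general, define a cycle on $T\times\square^m$ by
$$\gamma^*W=\mathrm{pr}_*\Big(\prod_{i\in J}\operatorname{div}P_i(y_i)\cdot(W\times\square^m)\Big).$$
The intersection is that of [Fu, §§2.3–2.4]. It is a class of dimension $r+m$ on $|W|_\gamma$, which has dimension at most $r+m$, so it is a well-defined cycle. It is admissible by Lemmas 1.1 and 2.4.

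Intersections with Cartier divisors commute and are additive in each divisor. Hence $\gamma\mapsto\gamma^*W$ commutes with faces. It takes degenerate cubes to degenerate cycles. By (5),
$$(\delta^0)^*W\equiv W\quad\text{modulo degenerate cycles}, \tag{6}$$
because any term containing a factor $\operatorname{div}R_i(y_i)$ is independent of $z_i$. For a face difference at the index $i$, the terms containing $\operatorname{div}R_i(y_i)$ cancel, and
$$(\gamma^0)^*W-(\gamma^1)^*W=\gamma'^*(\partial_i^0W-\partial_i^1W). \tag{7}$$
Here $\gamma'$ is obtained by deleting the components of index $i$.

### 2.4. Toric cubes and closures

**Proposition 2.5.** *Let $W$ be an admissible cycle on $T^\circ\times\square^n$. There is an $M$, depending only on $W$, with the following property. For every toric cube $\gamma$, every large $N$ and general $\theta$, the cycle $\gamma^*W$ extends.*

*Proof.* Let $F$ be a face of $\square^n$, and let $V$ be the closure in $T\times F$ of an irreducible component of $|W|\cap(T^\circ\times F^\circ)$. Then $\dim V\leqslant r+\dim F$. For each free index $i$, the functions $x_{i,0}=y_i$ and $x_{i,1}=1-y_i$ are nonzero on $V$. Choose $M$ so that Lemma 2.1 holds for every such $V$ and every subfamily of these functions.

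Let $\gamma$ be toric of dimension $m$, and let $F'$ be a face of $\square^m$. It suffices to show that the closure of $|W|_\gamma$ in $T\times\square^n\times\square^m$ has dimension at most $r+\dim F'$ over $F'^\circ$.

*Step 1: four types of indices.* Let $\zeta$ be a point of this closure over $F'^\circ$. It is a specialization of a point $\eta\in|W|_\gamma$, which lies over $V\cap(T\times F^\circ)$ for one of the pairs $(F,V)$. At $\zeta$, each free index $i$ of $F$ is of one of the following types, where $\varepsilon\in\{0,1\}$:

* (a) $y_i=t_i\notin\{0,1\}$;
* (b) $y_i\notin\{0,1,t_i\}$;
* (c) $y_i=\varepsilon$ and $g_{i,\varepsilon}P_i'(\varepsilon)=0$;
* (d) $y_i=\varepsilon$ and $g_{i,\varepsilon}P_i'(\varepsilon)\neq0$.

As in Lemma 2.4, an index of type (a) imposes one condition on $z$, and an index of type (b) imposes one on $\theta_i$.

In types (c) and (d), equation (4) gives $g_{i,\varepsilon}\mu_{i,\varepsilon}=0$. Dropping the index $i$, we have
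$$\begin{aligned}P'(0)&=(1-t)R(0)-tR'(0)+(g_1b-1+t)R(1)&&\text{if }a=0,\\ P'(1)&=tR(1)+(1-t)R'(1)-(t-g_0a)R(0)&&\text{if }b=0.\end{aligned}$$
The functions $R(0),R'(0),R(1),R'(1)$ are independent since $N\geqslant4$. For fixed $z$, neither expression vanishes identically on $\Theta_1$, and neither does $g_\varepsilon$. So an index of type (c) imposes one condition on $\theta_i$.

In type (d), put $\varphi_{i,\varepsilon}=g_\varepsilon R(\varepsilon)/P'(\varepsilon)$. For fixed $z$, this is a *nonconstant* function of $\theta_i$. Indeed $s=1$, so for $\varepsilon=0$ it depends on $c$ if $t\neq1$, and on $R'(0)$ if $t=1$. For $\varepsilon=1$ it depends on $c'$ if $t\neq0$, and on $R'(1)$ if $t=0$.

*Step 2: equations for the indices of type (d).* Let $S$ be the set of pairs $\alpha=(i,\varepsilon)$ of type (d). Write $P(y)=P(\varepsilon)+(y-\varepsilon)Q(y)$, so that $Q(\varepsilon)=P'(\varepsilon)$. By (4), the equation $P_i(y_i)=0$ gives in $\kappa(\eta)$
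$$x_\alpha=\mu_\alpha u_\alpha,$$
where $u_\alpha$ is a unit at $\zeta$ with value $\varphi_\alpha$. Since $x_\alpha(\eta)\neq0$, we have $S\subset S(\gamma)$.

The map $V_{S,M}\to V$ is proper, and it is an isomorphism where the $x_\alpha$ are invertible. A valuation of $\kappa(\eta)$ centred at $\zeta$ therefore lifts $\zeta$ to a point $(\xi,z)$ of $V_{S,M}\times F'^\circ$.

Let $\ell\in\Lambda(\xi)$. Then $\mu^\ell$ is a unit for this valuation. One of $\mu^{\pm\ell}$ is a polynomial monomial, so $\mu^\ell$ involves only variables that do not vanish on $F'^\circ$. Taking residues gives
$$x^\ell(\xi)=\mu^\ell(z)\,\varphi^\ell(z,\theta)\qquad(\ell\in\Lambda(\xi)). \tag{8}$$

*Step 3: the dimension count.* Fix $F$, $V$, the types of the indices, the set $S$, and the set $\Lambda=\Lambda(\xi)$, of rank $\rho$. There are finitely many choices. Consider the constructible set of triples $(\xi,z,\theta)\in V_{S,M}\times F'^\circ\times\Theta$ that satisfy the corresponding conditions and the equations (8).

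By Lemma 2.1, the point $\xi$ varies in dimension at most $r+\dim F-|S|+\rho$. The indices of types (a), (b) and (c) impose $\dim F-|S|$ conditions.

For fixed $(\xi,z)$, the equations (8) confine $\varphi\in\mathbb G_m^S$ to a coset of a subgroup of codimension $\rho$. The components of $\varphi$ are nonconstant functions on distinct factors of $\Theta$, and these factors have not been used by the other indices. So (8) imposes $\rho$ further conditions.

The set of triples thus has dimension at most
$$(r+\dim F-|S|+\rho)+\dim F'+\dim\Theta-(\dim F-|S|)-\rho=r+\dim F'+\dim\Theta .$$
Its general fibre over $\Theta$ has dimension at most $r+\dim F'$. The images of these finitely many fibres contain all the points $\zeta$. ∎

### 2.5. The localization theorem

*Proof of Theorem A.* The kernel of restriction to $T^\circ$ is $z_r(Z/X,\bullet)$, and its image consists of the cycles that extend. The quotient of $\underline z_r(T^\circ/X,\bullet)$ by these cycles is a cubical group with connections. We must show that its complex is acyclic. It is zero in degree zero.

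By Lemma 1.2, a class of degree $n\geqslant1$ is represented by an admissible cycle $W$ all of whose faces $\partial_i^\varepsilon W$ extend. We make the following choices, in this order:

1. an integer $M$ as in Proposition 2.5;
2. chains $\sigma,h,\nu$ as in Lemma 2.3;
3. an integer $N$ large enough for the finitely many cubes involved and their faces;
4. a point $\theta$ general for these cubes, for $W$, and for the closures of the cycles $\partial_i^\varepsilon W$.

By (6), modulo degenerate cycles,
$$W=\sigma^*W+d(h^*W)+\nu^*W .$$
The first term extends by Proposition 2.5. The last is a combination of cycles of the form (7). Each of these extends, since we may apply $\gamma'^*$ on $T$ to the admissible closure of $\partial_i^0W-\partial_i^1W$. Hence the class of $W$ is zero. ∎

**Remark 2.6.** Fix finitely many locally closed subsets $A\subset T^\circ$ and integers $r_A$. Let $z'$ be the subcomplex of $z_r(T^\circ/X,\bullet)$ defined by
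$$\dim|W|\cap(A\times F)\leqslant r_A+\dim F\quad\text{for all }A\text{ and }F.$$
Connections preserve these conditions. So does $\gamma^*$ for general $\theta$, by Lemma 2.4(2) applied to $|W|\cap(A\times\square^n)$ and $r_A$. The same proof therefore shows that the cycles of $z'$ that extend form a subcomplex quasi-isomorphic to $z'$.

Comparing two localization sequences and using (3) gives the following consequence, which involves only the groups of Binda and Saito.

**Corollary 2.7.** *Let $Z\subset X$ be closed and let $f:X'\to X$ be proper and an isomorphism over $U\setminus Z$. Put $Z'=f^{-1}(Z)$. Suppose that $D$ pulls back to Cartier divisors, again denoted by $D$, on $X'$, $Z$ and $Z'$. Then there is a long exact sequence*
$$\cdots\to\mathrm{CH}_r(Z'|D,n)\to\mathrm{CH}_r(Z|D,n)\oplus\mathrm{CH}_r(X'|D,n)\to\mathrm{CH}_r(X|D,n)\to\mathrm{CH}_r(Z'|D,n-1)\to\cdots$$

## 3. Deformation to the normal cone and intersection products

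Theorem A provides boundary maps $\partial:\mathrm{CH}_r((T\setminus Z)/X,n)\to\mathrm{CH}_r(Z/X,n-1)$. Together with §1.3 we now have the four operations from which Rost builds pullbacks [Ro, §§10–13]. We verify that his construction applies here, and we write $\mathrm{CH}(T)$ for $\bigoplus_{r,n}\mathrm{CH}_r(T/X,n)$.

### 3.1. Homotopy invariance and specialization

**Lemma 3.1.** *For a vector bundle $\pi:\mathcal V\to T$, the map $\pi^*:\mathrm{CH}(T)\to\mathrm{CH}(\mathcal V)$ is bijective.*

Note that the modulus condition on $\mathcal V$ is imposed at all valuations centred on $X$, including those at infinity in the fibres.

*Proof.* By localization and noetherian induction we may assume that $\mathcal V=T\times\mathbb A^1$. We may also assume that $k$ is infinite. Any finite set of admissible cycles on $\mathcal V$ can be restricted to $T\times\{c\}$ for general $c\in k$. This proves injectivity.

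For surjectivity, take a representative $W$ with vanishing faces. Pull it back along the flat map $\mathbb A^1\times\square\to\mathbb A^1$, $(x,z)\mapsto(1-z)x+zc$. For general $c$ the result satisfies (2). It has modulus because the original cube coordinates are unchanged. Its boundary is $\pm(W-\pi^*(W|_{x=c}))$. ∎

For a regular function $t$ on $T$, define
$$\mathrm{sp}_t=\partial\circ\{t\}:\mathrm{CH}_r(\{t\neq0\}/X,n)\to\mathrm{CH}_{r-1}(\{t=0\}/X,n).$$
This map commutes with flat pullbacks, proper pushforwards, the maps $c_f$, and external multiplication on the right by a class.

**Lemma 3.2.**

1. *Let $W\in z_r(T/X,n)$ satisfy $dW=0$ and $\dim|W|\cap(\{t=0\}\times F)\leqslant r-1+\dim F$ for all $F$. Then $\mathrm{sp}_t[W|_{t\neq0}]=[\operatorname{div}(t)\cdot W]$.*
2. *Let $p:T\to T'$ be a $U$-morphism such that $(p,t):T\to T'\times\mathbb A^1$ is flat. Then $\mathrm{sp}_t$ takes the pullback of a class on $T'$ to its pullback to $\{t=0\}$.*
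3. *For two regular functions $s,t$ we have $\mathrm{sp}_s\mathrm{sp}_t=\mathrm{sp}_t\mathrm{sp}_s$ on $\mathrm{CH}(\{st\neq0\})$.*

*Proof.* The equation $(t-1)y_0=t$ defines an admissible extension of $\{t\}(W|_{t\neq0})$ to $T$. Its differential is $\operatorname{div}(t)\cdot W$. This proves (1), and (2) is a special case.

For (3), consider the subcomplexes of cycles supported on $\{s=0\}$ and on $\{t=0\}$. Their intersection and sum consist of the cycles supported on $\{s=t=0\}$ and on $\{st=0\}$. They give a $3\times3$ diagram of short exact sequences, whose quotient terms are identified by Theorem A. The connecting maps of such a diagram anticommute, so $\partial_s\partial_t=-\partial_t\partial_s$. Using §1.3.2 we get
$$\mathrm{sp}_s\mathrm{sp}_t=-\partial_s\partial_t\{s\}\{t\}=-\partial_t\partial_s\{t\}\{s\}=\mathrm{sp}_t\mathrm{sp}_s .\qquad∎$$

### 3.2. Gysin maps

In the rest of this section the $U$-schemes under consideration are smooth over $k$.

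Let $i:Y\hookrightarrow T$ be a closed immersion of codimension $c$, with ideal $\mathscr I$. The deformation space $\mathscr D(T,Y)=\operatorname{Spec}\mathscr O_T[t,\mathscr I/t]$ equals $T\times\mathbb G_m$ over $t\neq0$. Its fibre at $t=0$ is the normal bundle $\pi:N_YT\to Y$. By Lemma 3.1, the formula
$$\pi^*i^*\alpha=\mathrm{sp}_t(\mathrm{pr}^*\alpha)$$
defines a map $i^*:\mathrm{CH}_r(T/X,n)\to\mathrm{CH}_{r-c}(Y/X,n)$.

**Proposition 3.3.**

1. *The map $i^*$ commutes with smooth base change, and with pushforward along proper morphisms transverse to $Y$.*
2. *If $p:T\to T'$ and $pi$ are smooth, then $i^*p^*=(pi)^*$.*
3. *For a second closed immersion $j:Z\hookrightarrow Y$, we have $j^*i^*=(ij)^*$.*
4. *If $dW=0$ and $W$ meets every $Y\times F$ properly, then $i^*[W]$ is represented by the intersection cycle $(Y\times\square^n)\cdot W$.*

*Proof.* In both cases of (1), the deformation space and the normal bundle commute with the base change. In (2), the morphism $\mathscr D(T,Y)\to T'\times\mathbb A^1$ is smooth, so Lemma 3.2(2) applies.

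For (3) we use the double deformation argument of [Ro, §§10–11]; see [Iv] for its form with any number of parameters. Let $\mathscr J$ be the ideal of $Z$ in $T$, and put
$$\overline{\mathscr D}=\operatorname{Spec}\mathscr O_T[s,t,\mathscr I/st,\mathscr J/s].$$
Take étale coordinates $(x,x',x'')$ with $\mathscr I=(x)$ and $\mathscr J=(x,x')$. Then $\overline{\mathscr D}$ has coordinates $(x/st,\,x'/s,\,x'',\,s,\,t)$. This shows the following.

* The open sets $\{s\neq0\}$ and $\{t\neq0\}$ are $\mathscr D(T,Y)\times\mathbb G_m$ and $\mathscr D(T,Z)\times\mathbb G_m$.
* The divisor $\{t=0\}$ is a vector bundle over $\mathscr D(Y,Z)$.
* The divisor $\{s=0\}$ is smooth over $Z\times\mathbb A^1$.

In particular $\mathscr N=\{s=t=0\}$ is a vector bundle over $N_ZY$.

Let $\beta$ be the pullback of $\alpha\in\mathrm{CH}(T)$ to $T\times\mathbb G_m^2$. Then $\mathrm{sp}_t\beta$ is the pullback of $i^*\alpha$. By flat pullback from $\mathscr D(Y,Z)$, the class $\mathrm{sp}_s\mathrm{sp}_t\beta$ is the pullback of $j^*i^*\alpha$ to $\mathscr N$.

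In the other order, $\mathrm{sp}_s\beta$ is the pullback of $(ij)^*\alpha$. By Lemma 3.2(2), the class $\mathrm{sp}_t\mathrm{sp}_s\beta$ is the pullback of $(ij)^*\alpha$ to $\mathscr N$. Lemmas 3.2(3) and 3.1 now give (3).

For (4), let $\widetilde W$ be the closure of $W\times\mathbb G_m$ in $\mathscr D(T,Y)\times\square^n$. Its part over $t=0$ and a face $F$ lies in the inverse image under $\pi$ of $|W|\cap(Y\times F)$. It therefore has dimension at most $r+\dim F$. So $\widetilde W$ is admissible and no component of a face lies in $\{t=0\}$, whence $d\widetilde W=0$.

Lemma 3.2(1) shows that $\pi^*i^*[W]$ is represented by $\operatorname{div}(t)\cdot\widetilde W$. This is the cycle of the normal cone. For a proper intersection it equals $\pi^*((Y\times\square^n)\cdot W)$, by the definition of intersection multiplicities [Fu, §7.1]. ∎

### 3.3. Pullbacks and products

**3.3.1.** Factor a $U$-morphism $f:T'\to T$ as a closed immersion $i:T'\to P$ followed by a smooth morphism $p:P\to T$, for instance through its graph. Put $f^*=i^*p^*$.

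This does not depend on the factorization. By passing to a fibre product, it is enough to compare $i$ with a lift $i':T'\to P'$ along a smooth morphism $g:P'\to P$. Factor $i'$ through $T'\times_PP'$. Parts (3), (1) and (2) of Proposition 3.3 then give $i'^*g^*=i^*$.

For a second morphism $f':T''\to T'$, use the factorization $T''\to T''\times T'\to T''\times P\to T$ of $ff'$. Parts (1) and (3) give $(ff')^*=f'^*f^*$.

**3.3.2.** *Proof of Theorem B.* Let $f:(Y,E)\to(X,D)$ be a morphism of pairs with smooth interiors. Define $f^*$ as the composite
$$\mathrm{CH}(U/X)\longrightarrow\mathrm{CH}(f^{-1}(U)/X)\xrightarrow{\ c_f\ }\mathrm{CH}((Y\setminus E)/Y),$$
where the first arrow is that of §3.3.1. It preserves codimension. The maps $c_f$ are transitive and commute with smooth pullbacks and Gysin maps. Hence §3.3.1 gives functoriality.

Proposition 3.3(4), applied to the graph of $f$, shows that $f^*$ is the usual pullback on cycles whose inverse image has the expected dimension over every face. In particular it agrees with the pullbacks defined by moving lemmas wherever those exist.

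The diagonal is a morphism of pairs
$$\Delta_X:(X,D+D')\to(X\times X,\ D\times X+X\times D').$$
We define $\alpha\cdot\beta=\Delta_X^*(\alpha\times\beta)$.

By Lemma 1.2, exchanging the factors takes $\alpha\times\beta$ to $(-1)^{nn'}\beta\times\alpha$. This gives commutativity. We have $(f\times1)^*(\alpha\times\beta)=f^*\alpha\times\beta$, since each step in the construction of $f^*$ commutes with multiplication by $\beta$. By symmetry,
$$(f\times g)^*(\alpha\times\beta)=f^*\alpha\times g^*\beta .$$
Compatibility of products with pullbacks follows from functoriality. So does associativity, since both triple products are the pullback of the external product along $X\to X^3$.

Finally, let $f:Y\to X$ be proper, with $f^*D$ and $f^*D'$ defined and with smooth complements. On interiors, $1\times f$ is transverse to the diagonal, whose inverse image is the graph of $f$. Proposition 3.3(1) and (3) of §1.1 give $f_*(f^*\alpha\cdot\beta)=\alpha\cdot f_*\beta$. ∎

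## 4. The moving lemma for affine pairs

We now prove Theorem C. As in the method of Chow, Bloch and Levine, we lower the excess of intersection one step at a time. Each step uses a function on a family of curves, in the spirit of Quillen's proof of the Gersten conjecture. The cycles must first be extended to the boundary of these curves, and this is where localization is needed.

We may assume that $k$ is infinite. By (3) of §1.1 we may normalize $X$ and treat its components separately. Replacing $k$ by the field of constants, we may assume that $U$ is geometrically integral. If $D=\emptyset$, the theorem is the moving lemma for Bloch's complex on a smooth affine scheme [Le1, Part I, Chapter II, §3.5]. So we assume that $D\neq\emptyset$ and put $p=\dim X$.

For $A\in\mathcal W\cup\{U\}$ and a face $F$, put $\nu=\nu(A,F)=\dim A+\dim F-q$. A cycle $W$ has *excess at most $e$* if $\dim|W|\cap(A\times F)\leqslant\nu+e$ for all $A\in\mathcal W$ and all $F$. Such cycles form a subcomplex $z_{(e)}$ of $z^q(X|D,\bullet)$. We have $z_{(0)}=z^q_{\mathcal W}$ and $z_{(q)}=z^q$.

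### 4.1. A family of curves

**4.1.1.** Embed $X$ as a closed subscheme of an affine space, and let $\overline X$ be its projective closure. Put
$$X_\infty=\overline X\setminus X,\qquad X^+=\overline X\setminus(\overline D\cap X_\infty).$$
Then $(X^+,D)$ is a pair. Only valuations centred on $D$ matter in (1), so $z_r(U/X^+,\bullet)=z_r(X|D,\bullet)$.

Let $\sigma_0$ be the cube of the equation of the hyperplane at infinity. For a tuple $\sigma=(\sigma_1,\dots,\sigma_{p-1})$ of cubic forms, define $C\subset X\times\overline X$ by
$$\sigma_0(x)\sigma_i(x')=\sigma_i(x)\sigma_0(x')\qquad(1\leqslant i\leqslant p-1). \tag{9}$$
It is proper over the first factor and contains the diagonal. Since $\dim(\overline D\cap X_\infty)\leqslant p-2$, we have $C\subset X\times X^+$ for general $\sigma$.

Let $C^\circ$ be the open set where $x'\notin D$, and replace $C$ by the schematic closure of $C^\circ$. The pullback $D_C$ of $D$ along the second projection is then a Cartier divisor. It is affine, being closed in $X\times D$.

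Call a point $x\in U(\bar k)$ *good* if the fibre over $x$ defined by (9) is an irreducible curve, smooth at $x$. This curve meets $\overline D$ by the projective dimension theorem, and hence it meets $D$.

**Lemma 4.1.** *Take finitely many geometric points $(x,x')$ of $C^\circ$ with $x$ good. There is a regular function $K$ on $C^\circ$, equal to $1$ on the diagonal, with the following properties.*

1. *$K\in I^m\cdot H^0(C,\mathscr O(mD_C))$ for some $m\geqslant1$, where $I\subset\mathscr O(X)$ is the ideal of $D$, acting through the first projection.*
2. *$K\neq1$ at the chosen points with $x\neq x'$.*
3. *At the chosen points with $x=x'$, the function $K-1$ has a simple zero on the fibre $C_x$.*

*Proof.* Since $D_C$ is affine, the maps $H^1(C,\mathscr O((m-1)D_C))\to H^1(C,\mathscr O(mD_C))$ are surjective. These are finite modules over the noetherian ring $\mathscr O(X)$, so the maps are bijective for large $m$. All sections over $D_C$ then lift, and $\mathscr O(mD_C)$ is generated by global sections $h_j$. This is the argument of the Zariski–Fujita theorem.

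On the diagonal the $h_j$ generate $I^{-m}$. As $X$ is affine, there are $f_j\in I^m$ such that $K_0=\sum f_jh_j$ equals $1$ on the diagonal.

Global generation also shows that $C^\circ$ is proper over an affine scheme. Thus $C^\circ\to\operatorname{Spec}\mathscr O(C^\circ)$ is proper with connected fibres. If $x$ is good, the irreducible curve $C_x$ meets $D_C$, so $(x,x)$ is isolated in its fibre. By Zariski's main theorem, the morphism is an isomorphism over a neighbourhood of the image of $(x,x)$. Functions vanishing on the diagonal therefore generate its ideal near $(x,x)$, and have no other common zero over $x$.

Choose a finite-dimensional space $B$ of generators of the ideal of the diagonal in $\mathscr O(C^\circ)$. Choose $f\in I$ that vanishes at none of the chosen points $x$. For large $l$ we have $B\subset H^0(C,\mathscr O(lmD_C))$. Then $K=K_0^l+f^{lm}b$ has the required properties for general $b\in B$. ∎

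**4.1.2.** Let $\overline W$ be an admissible cycle of codimension $q$ for $(X^+,D)$, and let $W$ be its restriction to $U$. For $A\in\mathcal W\cup\{U\}$ and a face $F$, put
$$\Gamma_{A,F}=\{(x,x',y)\ :\ x\in A,\ y\in F,\ (x',y)\in|\overline W|,\ (x,x')\in C\}.$$
Its diagonal part is $|W|\cap(A\times F)$.

**Lemma 4.2.** *For general $\sigma$, the off-diagonal part of $\Gamma_{A,F}$ has dimension at most $\nu+1$. Each of its components of dimension $\nu+1$, and each component of the diagonal part, contains a point with $x$ good.*

*Proof.* Fix geometric points $x\in U$ and $x'\in X^+\setminus D$. The equations (9) define a linear space of tuples $\sigma$. It has codimension $p-1$ if $x\neq x'$, and codimension $0$ otherwise.

For a general member of this space, the fibre over $x$ is the intersection of $\overline X$ with $p-1$ general cubics through $x$ and $x'$. These cubics embed the complement of the two points, and their differentials at $x$ are arbitrary. By Bertini's irreducibility theorem [Jo, Théorème 6.3], the point $x$ is good.

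Goodness is a constructible condition on $(\sigma,x)$. Before imposing (9), the triples $(x,x',y)$ form a set of dimension at most $\nu+p$. Counting dimensions over the space of tuples $\sigma$ shows that, for general $\sigma$, the off-diagonal part has dimension at most $\nu+1$. Its subset where $x$ is not good has dimension at most $\nu$. The same count shows that good points are dense in each component of the diagonal part. ∎

### 4.2. Lowering the excess

**4.2.1.** Choose $\sigma$ general for all components of $\overline W$ and of its faces, and for all $A$ and $F$. Choose a point with $x$ good in each of the components named in Lemma 4.2, and let $K$ be given by Lemma 4.1.

Let $U'\subset U$ be the open set of $x$ such that (9) and $K=1$ cut out the diagonal transversally at $(x,x)$. Let $\mathscr R$ be the complement of the diagonal of $U'$ in $\{K=1\}$. It is closed in $\{K=1\}$.

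Suppose that $\dim|W|\cap(A\times F)\leqslant\nu+e$. Our choices give
$$\dim\Gamma_{A,F}\leqslant\max(\nu+1,\nu+e),\qquad\dim\Gamma_{A,F}|_{\mathscr R}\leqslant\max(\nu,\nu+e-1). \tag{10}$$
For $A=U$ we may always take $e=0$.

Intersect $U\times\square\times\overline W$ with the divisors (9) and then with the divisor $1-y_0K=0$, where $y_0$ is the new first coordinate. Push the result forward to $U\times\square^{n+1}$, and call the cycle obtained $H(\overline W)$. The projection is proper on the support, because $|\overline W|$ is closed in $X^+\times\square^n$ by (1), and $C$ is proper over $X$.

The support misses $y_0=0$. On it, $y_0=1/K$ is determined by the other coordinates. Hence (10), for $A=U$, shows that the intersection is proper and that $H(\overline W)$ satisfies (2).

We check the modulus condition. Let $v$ be a valuation at a point $(x,x',y_0,y)$ of the support, centred on $X$ through $x$. It has a centre on $C$ by properness. Let $v(D)$ and $v'(D)$ denote the values of the equations of $D$ through $x$ and through $x'$. Lemma 4.1(1) gives
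$$[y_0]_v\geqslant v(K)\geqslant m\,(v(D)-v'(D)).$$
Since $\overline W$ has modulus, it follows that
$$v(D)\leqslant[y_0]_v+v'(D)\leqslant[y_0]_v+[y_1]_v+\dots+[y_n]_v .$$
Thus $H(\overline W)$ is admissible for $(X,D)$.

On the face $y_0=1$, the diagonal of $U'$ contributes $W$ with multiplicity one. The remaining contribution $W'$ is supported on the image of the part over $\mathscr R$. The construction commutes with the other faces and preserves degenerate cycles, so
$$dH(\overline W)+H(d\overline W)=-(W+W'). \tag{11}$$
The bounds (10) have two further consequences.

* If $W$ has excess at most $e$, with $e\geqslant1$, then $W'$ has excess at most $e-1$.
* If $W$ has excess zero, then so does $H(\overline W)$. This includes the case where $\overline W$ is supported on $X_\infty$.

**4.2.2.** *Proof of Theorem C.* Consider a homology class of $z^q(X|D,\bullet)/z_{(0)}$ that comes from $z_{(e)}/z_{(0)}$, with $e\geqslant1$. Apply Remark 2.6 to $z_{(e)}$ and to $z_{(0)}$, for the open immersion $U\subset X^+\setminus D$. It shows that the class has a representative $W\in z_{(e)}$ that extends to an admissible cycle $\overline W$ for $(X^+,D)$.

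We have $dW\in z_{(0)}$, so $H(d\overline W)\in z_{(0)}$. By (11), the class is also represented by $-W'\in z_{(e-1)}$. Descending induction on $e$ shows that it is zero. Hence the quotient complex is acyclic. ∎

### 4.3. Projective pairs

Let $X$ be the blow-up of $\mathbb P^2$ at a rational point, with exceptional curve $E$. Let $D$ be the inverse image of a line missing that point.

The only integral curve on $X$ disjoint from $D$ is $E$. So $z^1(X|D,0)=\mathbb Z\cdot E$, whereas $z^1_{\{E\}}(X|D,0)=0$. The class of $E$ in $\mathrm{CH}^1(X|D,0)$ is nonzero, because its image in $\operatorname{Pic}X$ is nonzero.

The moving lemma therefore fails for this smooth projective pair. Theorem B still applies to it, and in particular defines the self-intersection of $E$ in $\mathrm{CH}^2(X|2D,0)$.
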